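\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tay}{Tay}

\begin{document}

\title[Stability thresholds of complete intersections]{Stability thresholds of complete intersections of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

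\begin{abstract}
We prove that every smooth complete intersection of degree $D\geq 3$ and dimension $n\geq 100D^7$ is K-stable, whatever its codimension and multidegree. Consequently, every projective manifold whose dimension is this large compared with its degree admits a K\"ahler--Einstein metric. When no equation is a quadric and the dimension is large enough, we also determine the least value of the $\delta$-invariant and of Xia's pluripotential-theoretic threshold in each family.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subseteq\PP^{n+c}$ be a smooth complex complete intersection of dimension $n$, cut out by forms of degrees $2\leq d_1\leq\dots\leq d_c$. Let $H$ be the hyperplane class. We set
\[
D=\prod_a d_a\,,\qquad e=\sum_a(d_a-1)\,,\qquad r=n+1-e\,,
\]
so that $(H^n)=D$ and $-K_X=rH$.

A Fano manifold carries a K\"ahler--Einstein metric exactly when it is K-polystable (\cite{CDS15}, \cite{Tia15}). K-stability is decided by one number. Following \cite{FO18} and \cite{BJ20}, put
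\[
\delta(L)=\inf_E\frac{A_X(E)}{S_L(E)}\,,\qquad S_L(E)=\frac1{(L^n)}\int_0^\infty\vol(L-tE)\,\mathrm dt\,,
\]
where $E$ is a prime divisor over $X$ and $A_X(E)$ is its log discrepancy. Then $X$ is K-stable if and only if $\delta(-K_X)>1$ (\cite{Fuj19}, \cite{Li17}, \cite{LXZ22}). Xia defined a second threshold $\delta_{\mathrm{pp}}$, in which singularity types of quasi-plurisubharmonic functions replace divisors. For $L=-K_X$, he proved that $\delta_{\mathrm{pp}}\geq\delta$, with equality if $\delta<\frac{n+1}n$ (\cite[Theorem~1.1]{Xia23}).

The remaining difficulty is to estimate these thresholds on a given manifold. The most classical test case is the following.

\begin{conjecture}[see \cite{CDG26}, and {\cite[Problem~6]{XZ26}} for $c=1$]\label{conj}
Every smooth Fano complete intersection of degree $D\geq3$ is K-stable.
\end{conjecture}

Our main theorem proves this for every multidegree, in all but finitely many dimensions.

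\begin{theorem}\label{thm:main}
If $D\geq3$ and $n\geq100D^7$, then $X$ is K-stable.
\end{theorem}

Manifolds of small degree are complete intersections, so we obtain:

\begin{corollary}\label{cor:KE}
Every connected closed submanifold of a complex projective space, of degree $D$ and dimension $n\geq100D^7$, admits a K\"ahler--Einstein metric.
\end{corollary}

Campo--DeVleming--Duarte Guerreiro \cite{CDG26} proved that the \emph{general} member of each family is K-stable, and we use their theorem. In codimension $c\geq2$, K-stability of \emph{every} smooth member was known for two quadrics (\cite{AGP06}), for index one when $n\geq10c$ (\cite{Zhu20}) or when $X$ is a divisor in a quadric (\cite{Hu26}), and in dimension at most three (see \cite{AZ23}). To our knowledge, it was open in large dimension already for the multidegrees $(2,3)$ and $(2,2,2)$. For hypersurfaces, see \cite{Fuj19b}, \cite{AZ22}, \cite{AZ23} in small index, \cite{SS17}, \cite{LX19}, \cite{Ope26} for cubics, and \cite{LiuXu26} for quartics.

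The method also computes the thresholds.

\begin{theorem}\label{thm:sharp}
There is an explicit number $J(e)$ with the following property. If $d_1\geq3$ and $n\geq100J(e)D^6$, then for $L=-K_X$,
\[
\delta_{\mathrm{pp}}\geq\delta\geq\frac{n(n+1)}{n(n+1)-e(e-1)}\,.
\]
For each such multidegree and dimension, both inequalities are equalities for some smooth $X$.
\end{theorem}

For $c=1$, this number appears in \cite{AZ22} as a local threshold at generalized Eckardt points. The condition $d_1\geq3$ cannot simply be dropped, see Example~\ref{ex:quadrics}. We do not prove Conjecture~\ref{conj} outside the range of Theorem~\ref{thm:main}.

\medskip
\textbf{Philosophy behind the theorems}

After extending scalars to the valued field $(\C(X),\ord_E)$, an arbitrary divisor $E$ becomes a polydisc in $X$, as with Dwork's generic discs. We call its parametrization a \emph{chart}. The log discrepancy is the valuation of a Jacobian, and $S_H(E)$ is bounded by valuations of Wronskians. Unlike a divisor, a chart can be shrunk towards its centre in any direction. This writes $S$ as an explicit term minus an integral of invariants of convex bodies, somewhat as Xia writes radial functionals as integrals along test curves. The integral measures how far the chart is from being linear. The errors caused by non-linearity are at most $O(1/n)$ times the same quantity, so in large dimension the integral absorbs them.

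\medskip
\textbf{Strategy of the proof}

We shrink along $c$ lines, one for each equation, having high contact with $X$. This gives
\[
(n+1)S\leq A+\sum_a(d_a-1)\theta_a-\frac{B}{2(D+1)^2}\,,
\]
where $\theta_a$ records the size of the $a$-th equation on the $a$-th line and $B\geq0$ is the non-linearity. Smoothness bounds $\theta_a$ by roughly $A/n$. This step refines the classical argument by which smoothness restricts the weights of a one-parameter subgroup (compare \cite{Ben13}).

The lines exist provided that the chart is non-linear in few directions. We ensure this in two ways. For Theorem~\ref{thm:main}, we use the moduli continuity method (see \cite{SS17}, \cite{LX19}) and the semistability of the tangent sheaf of the limit (\cite{DGP24}). For Theorem~\ref{thm:sharp}, we use convex geometry alone.

\medskip
\textbf{Organization of the paper}

Sections~\ref{sec:setup} and~\ref{sec:lead} introduce charts and their convex bodies. Section~\ref{sec:adapt} proves the estimate above. Section~\ref{sec:lines} constructs the lines, and Section~\ref{sec:core} bounds the $\theta_a$. The theorems are proved in Section~\ref{sec:thr}. Section~\ref{sec:further} lists some open problems.

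\medskip
\textbf{Conventions}

We assume $D\geq3$ and write $d=d_c$, $e_a=d_a-1$, $N=n+c+1$. Note that $2c\leq D$ and $2\leq e\leq D-1$. The indices $a,b$ run from $1$ to $c$. Forms are homogeneous polynomials of positive degree. Valuations are additive.

\section{Setup}\label{sec:setup}

In this section, we define charts and relate them to divisors.

\subsection{Valued fields}

A \emph{valued field} is an algebraically closed field $\K\supseteq\C$ with a surjective valuation $v:\K^*\to\R$, trivial on $\C$. Any field with a real valuation trivial on $\C$ embeds in one. Extensions of $\K$ are always valued fields. We write $O$ for the valuation ring, $\m$ for its maximal ideal, and $s^t$ for an element of valuation $t$. The valuation of a vector or polynomial is the least valuation of its coefficients.

A \emph{lattice} $\Lambda\subseteq\K^N$ is the $O$-span of a basis. A polynomial has valuation $\geq t$ at all points of $\Lambda$ if and only if its coefficients in a basis of $\Lambda$ do. In that case, its differential at any point of $\Lambda$ also has valuation $\geq t$ on $\Lambda$.

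A derivation $\partial$ is \emph{bounded} if $v(\partial x)\geq v(x)$ for all $x$. Commuting bounded derivations $\partial_1,\dots,\partial_q$ define a ring homomorphism
\[
\Tay(x)=\sum_\alpha\frac{\partial^\alpha x}{\alpha!}\,u^\alpha\,,
\]
and all coefficients of $\Tay(x)$ have valuation $\geq v(x)$.

\begin{lemma}\label{lem:der}
Let $\K'$ be an extension of $\K$ with a transcendence basis $t_1,\dots,t_q$ of integral elements whose residues are algebraically independent over $O/\m$. Then the $\partial/\partial t_i$ are bounded on $\K'$.
\end{lemma}

\begin{proof}
On $\K(t)$, $v$ is the Gauss valuation, so these derivations are bounded and extend to the completion $F$. The value group is $\R$ and the residue characteristic is zero, so every finite extension of $F$ is unramified. Its valuation ring is generated over that of $F$ by a root $y$ of a monic integral polynomial $P$, with $P'(y)$ a unit. Differentiating $P(y)=0$ shows that the derivations preserve this ring. Finally, every non-zero element is a unit times an element of $\K$.
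\end{proof}

\subsection{Charts}

Until the end of Section~\ref{sec:core}, let $f_a\in O[x_0,\dots,x_{N-1}]$ be forms of degrees $d_a$ whose reductions define a smooth complete intersection. Let $\hat X\subseteq\K^N$ be their zero set. Smoothness gives, for $0\neq x\in\hat X$:
\begin{equation}\label{eq:smooth}
\text{the covectors } s^{-e_av(x)}\,\mathrm df_a(x)\text{ are integral and independent modulo }\m\,.
\end{equation}
Put $\cR=O[x]/(f_1,\dots,f_c)$ and $R=\cR\otimes\K$. The module $\cR_m$ is free of rank $h_m\sim Dm^n/n!$.

\begin{definition}
A \emph{chart} is a series $\gamma=\sum\gamma_\alpha u^\alpha\in O[[u_1,\dots,u_n]]^N$ such that $f_a(\gamma)=0$ for all $a$, $v(\gamma(0))=0$, the $\gamma_\alpha$ generate a lattice $\Lambda$, and
\[
A(\gamma):=v\Big(\gamma(0)\wedge\frac{\partial\gamma}{\partial u_1}(0)\wedge\dots\wedge\frac{\partial\gamma}{\partial u_n}(0)\Big)<\infty\,.
\]
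Its \emph{defect} $j\geq c$ is the codimension of the span of these $n+1$ vectors in $\Lambda/\m\Lambda$.
\end{definition}

Since $A(\gamma)<\infty$, the series $\gamma$ parametrizes a formal neighbourhood of a point of $X$. So $g\mapsto g(\gamma)$ is injective on $R_m$. Consider the matrix of Taylor coefficients of an $O$-basis of $\cR_m$. Let $\det_I$ be its minor indexed by a set $I$ of $h_m$ exponents. We define
\[
\sigma_m(\gamma)=\inf_Iv({\det}_I)\,,\qquad S(\gamma)=\varlimsup_{m\to\infty}\frac{\sigma_m(\gamma)}{mh_m}\,.
\]
If $(g_i)$ is an $O$-basis of $\cR_m$ and $g_i(\gamma)\in s^{t_i}O[[u]]$, then clearly
\begin{equation}\label{eq:basis}
\sigma_m(\gamma)\geq\sum_it_i\,.
\end{equation}

The following \emph{admissible changes} preserve $A$, $j$ and, by the Cauchy--Binet formula, $S$: extending $\K$; multiplying $\gamma$ by a unit of $O[[u]]$; applying an $O$-automorphism of $O[[u]]$ fixing the origin; making an invertible $O$-linear change of the $x_i$, or of equations of the same degree.

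\begin{example}\label{ex:div}
Let $X$ be defined over $\C$ and let $E$ be a prime divisor over $X$. Take \'etale coordinates $t_1,\dots,t_n$ at the generic point of $E$, with $E=\{t_1=0\}$. The derivations $\partial_1=t_1\,\partial/\partial t_1$ and $\partial_i=\partial/\partial t_i$ ($i\geq2$) of $\C(X)$ commute and are bounded for $v=\ord_E$. Let $x\in\C(X)^N$ be the vector of homogeneous coordinates, divided by one that does not vanish on the centre of $E$.

Then $\gamma=\Tay(x)$ is a chart over any valued field containing $\C(X)$. The Jacobian formula gives $A(\gamma)=A_X(E)$. The $\gamma_\alpha$ generate a lattice because they are defined over a discrete valuation ring and $R_1$ injects into the power series. Applying \eqref{eq:basis} to bases compatible with $\ord_E$ gives $S(\gamma)\geq S_H(E)$.
\end{example}

\section{Leading exponents}\label{sec:lead}

In this section, we study the effect of shrinking a chart $\gamma$.

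Fix weights $\omega_1,\dots,\omega_n>0$. Write $|\alpha|_\omega=\sum\omega_i\alpha_i$ and $|I|_\omega=\sum_{\alpha\in I}|\alpha|_\omega$. For $\lambda>0$ and $0\neq g\in R_m$, with $g(\gamma)=\sum g_\alpha u^\alpha$, put
\[
v_\lambda(g)=\min_\alpha\big(v(g_\alpha)+\lambda|\alpha|_\omega\big)\,.
\]
Among the minimizing $\alpha$, take those of least weight, and among them the lexicographically least. This is the \emph{leading exponent} of $g$. Both $v_\lambda$ and the leading exponent are additive under products. Let $I_m(\lambda)$ be the set of leading exponents in degree $m$, and put
\[
W_m(\lambda)=|I_m(\lambda)|_\omega\,,\qquad\sigma_m(\lambda)=\min_I\big(v({\det}_I)+\lambda|I|_\omega\big)\,.
\]

\begin{lemma}\label{lem:lead}
The space $R_m$ has a basis $(g_i)$ with distinct leading exponents. For any such basis, these exponents make up $I_m(\lambda)$, and
\[
v_\lambda\Big(\sum c_ig_i\Big)=\min_iv_\lambda(c_ig_i)\,,\qquad\sigma_m(\lambda)=\phi+\sum_iv_\lambda(g_i)\,,
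\]
where $\phi$ is the valuation of the determinant expressing an $O$-basis of $\cR_m$ in terms of $(g_i)$. Moreover, $W_m$ is non-increasing and
\begin{equation}\label{eq:int}
\sigma_m(\lambda)=\sigma_m(\gamma)+\int_0^\lambda W_m\,.
\end{equation}
\end{lemma}

\begin{proof}
Choose $I$ minimizing $\big(v(\det_I)+\lambda|I|_\omega,\ |I|_\omega,\ \sum_{\alpha\in I}\alpha\big)$ lexicographically. By Cramer's rule, the basis dual to the Taylor coefficients indexed by $I$ has set of leading exponents $I$. Distinct leading terms cannot cancel, which gives the description of $I_m(\lambda)$ and the two formulae. The function $\sigma_m(\lambda)$ is concave and locally piecewise linear, and it tends to $\sigma_m(\gamma)$ as $\lambda\to0$. Its right derivative is $|I|_\omega=W_m(\lambda)$.
\end{proof}

The sets $I_m(\lambda)$ form a graded semigroup. Let $\Delta(\lambda)\subseteq\R_{\geq0}^n$ be the closed convex hull of $\bigcup_m m^{-1}I_m(\lambda)$.

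\begin{lemma}\label{lem:body}
The limit $W(\lambda)=\lim_m(n+1)W_m(\lambda)/(mh_m)$ exists in $[0,\infty]$. If it is finite, then $\Delta(\lambda)$ is compact, $n!\vol\Delta(\lambda)\geq D$, and $W(\lambda)/(n+1)$ is the mean of $|\cdot|_\omega$ over $\Delta(\lambda)$.
\end{lemma}

\begin{proof}
If $\beta\in I_k$, then $I_m\supseteq p\beta+I_{m-pk}$ with $p=\lfloor m/2k\rfloor$. Hence $\varliminf W_m/(mh_m)\geq2^{-n-1}|\beta|_\omega/k$, and the limit is infinite if $\Delta$ is unbounded.

Suppose that $\Delta$ is compact. By \cite{KK12} (see also \cite[Th\'eor\`eme~1.12]{Bou14}), the sets $m^{-1}I_m$ equidistribute in $\Delta$ and their cardinalities grow like $m^{\dim\Delta}$. Thus $\dim\Delta=n$. By the same theorem, $h_m\sim m^n\vol(\Delta)/\iota$, where $\iota\geq1$ is the index in $\mathbb Z^{n+1}$ of the group generated by the semigroup.
\end{proof}

The next estimate compares $\Delta$ with a pyramid. Such comparisons are familiar from \cite{AZ23}.

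\begin{lemma}\label{lem:gain}
Let $n\geq2$ and $\omega=(1/d_1,\dots,1/d_c,1,\dots,1)$. If $I_1(\lambda)$ contains an element $\beta$ of weight $T\geq1$, then
\[
W(\lambda)\geq n+T-1-\log T\geq n+\frac{(T-1)^2}{2T}\,.
\]
\end{lemma}

\begin{proof}
We may assume $W(\lambda)<\infty$. Use polar coordinates at $\beta$. A uniformly distributed point of $\Delta$ is $(1-t)\beta+tp$, where $p\in\partial\Delta$, and $t\in[0,1]$ is independent of $p$ with density $nt^{n-1}$. Hence $W(\lambda)=T+n\,\mathbb E|p|_\omega$.

Let $h\leq1$. The segments $[\beta,p]$ with $|p|_\omega\leq h$ lie in the convex hull of $\beta$ and the simplex $\{|\cdot|_\omega\leq h\}$. This hull has volume $DTh^{n-1}/n!$. So $|p|_\omega\leq h$ with probability at most $Th^{n-1}$. Integrating over $0\leq h\leq T^{-1/(n-1)}$, we get
\[
n\,\mathbb E|p|_\omega\geq(n-1)T^{-1/(n-1)}\geq n-1-\log T\,.
\]
Finally, $T-1-\log T=\int_1^T\frac{t-1}t\,\mathrm dt\geq\frac{(T-1)^2}{2T}$.
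\end{proof}

\section{Adapted charts}\label{sec:adapt}

In Sections~\ref{sec:adapt}--\ref{sec:core}, the weights are those of Lemma~\ref{lem:gain}.

\begin{definition}
A chart is \emph{adapted} if
\[
\gamma=\eta+\sum_{i=1}^nu_i\xi_i+\sum_{a=1}^cu_a^{d_a}\nu_a+(\text{terms of weight}>1)\,,
\]
where $f_a(\xi_a)\neq0$ for all $a$, and $f_b(\xi_a)=0$ whenever $b>a$ and $d_b=d_a$. We then set $\tau_a=v(f_a(\xi_a))$ and $\theta_a=\tau_a/d_a\geq0$.
\end{definition}

Let $\gamma$ be adapted. The coefficient of $u_a^{d_a}$ in $f_b(\gamma)=0$ shows that $\mathrm df_b(\eta)\nu_a$ is $0$ if $d_b<d_a$, and is $-f_b(\xi_a)$ if $d_b=d_a$. Hence $\det(\mathrm df_b(\eta)\nu_a)=\pm\prod f_a(\xi_a)$. The $\mathrm df_b(\eta)$ vanish on $\eta$ and on the $\xi_i$. By \eqref{eq:smooth}, the vectors $\eta,\xi_i,\nu_a$ therefore form a basis of $\K^N$, with
\begin{equation}\label{eq:det}
v\big(\det(\eta,\xi_1,\dots,\xi_n,\nu_1,\dots,\nu_c)\big)=A(\gamma)+\sum_a\tau_a\,.
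\end{equation}

Let $y_0,\dots,y_{n+c}$ be the dual coordinates. Give $y_i$ the weight $\omega_i$, where $\omega_0=0$ and $\omega_{n+a}=1$. Up to terms of weight $>1$, the series $y_0(\gamma)$, $y_i(\gamma)$, $y_{n+a}(\gamma)$ are $1$, $u_i$, $u_a^{d_a}$. Any weight $>1$ is at least $1+1/D$. So there is a least $\lambda^*\geq0$ such that
\[
v(y_i(\gamma_\alpha))+\lambda^*|\alpha|_\omega\geq\lambda^*\omega_i\quad\text{for all }i,\alpha\,.
\]
Let $T(\lambda)$ be the largest weight in $I_1(\lambda)$. For $0<\lambda<\lambda^*$, some $y_i$ has $v_\lambda(y_i)<\lambda\omega_i$, so $T(\lambda)\geq1+1/D$. We define
\[
B=\int_0^{\lambda^*}T(\lambda)\,\mathrm d\lambda\,,\qquad\Lambda^*=\{x\in\K^N:v(y_i(x))\geq\lambda^*\omega_i\text{ for all }i\}\,.
\]
By \eqref{eq:int}, $B$ is finite. The slope of $\lambda\mapsto v_\lambda(y_i)$ is at most $T(\lambda)$, hence
\begin{equation}\label{eq:incl}
s^B\Lambda\subseteq\Lambda^*\,.
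\end{equation}

A monomial $y^\beta$ is \emph{standard} if $\beta_a<d_a$ for $1\leq a\leq c$. For $\lambda>\lambda^*$, the standard monomials of degree $m$ have distinct leading exponents, and $v_\lambda(y^\beta)=\lambda|\beta|_\omega$. There are $h_m$ of them, so they form a basis of $R_m$. Thus there are unique relations
\[
G_a=y_a^{d_a}-(\text{a combination of standard monomials})\in(f_1,\dots,f_c)\,.
\]

\begin{lemma}\label{lem:rel}\leavevmode
\begin{enumerate}
\item Every monomial of $G_a$ other than $y_a^{d_a}$ and $y_0^{e_a}y_{n+a}$ has weight $>1$.
\item $G_a$ has valuation $\geq\lambda^*$ on $\Lambda^*$, and valuation $\geq-d_aB$ on $\Lambda$.
\item The products $G^ky^\beta$, with $k\in\mathbb Z_{\geq0}^c$ and $y^\beta$ standard, form a basis of $\K[y]$ that is unitriangular with respect to the monomials.
\item We have $f_b=\sum_ag_{ba}G_a$, where $g_{ba}=0$ if $d_a>d_b$, and $g_{ba}=f_b(\xi_a)$ if $d_a=d_b$.
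\end{enumerate}
\end{lemma}

\begin{proof}
The series of $y_a^{d_a}-y_0^{e_a}y_{n+a}$ has only terms of weight $>1$. The lowest-weight terms of distinct standard monomials cannot cancel, so (1) holds.

By Lemma~\ref{lem:lead}, each term of $G_a$ has $v_\lambda\geq v_\lambda(y_a^{d_a})=\lambda$ for $\lambda>\lambda^*$. Letting $\lambda\to\lambda^*$ and using \eqref{eq:incl} gives (2).

Order monomials by increasing weight, and then by decreasing degree in $y_1,\dots,y_c$. By (1), the first monomial of $G_a$ is $y_a^{d_a}$. This gives (3). In particular, the $G_a$ generate the ideal of $X$. By (1), $G_{b}(\xi_a)=0$ if $b\neq a$ and $d_b\leq d_a$, while $G_a(\xi_a)=1$. Evaluating at $\xi_a$ gives (4).
\end{proof}

\begin{proposition}\label{prop:energy}
For an adapted chart,
\[
(n+1)S(\gamma)\leq A(\gamma)+\sum_ae_a\theta_a-\frac B{2(D+1)^2}\,.
\]
\end{proposition}

\begin{proof}
Let $\phi_m$ be the valuation of the determinant expressing an $O$-basis of $\cR_m$ in the standard monomials. We first compute $\phi_m$.

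Let $g$ run over lifts of homogeneous $O$-bases of $\cR$. The products $f^kg$ of degree $m$ form an $O$-basis of $O[x]_m$. Express them in the basis $G^ky^\beta$. By Lemma~\ref{lem:rel}(4), the matrix $(g_{ba})$ is triangular after reordering the indices, with diagonal entries $f_a(\xi_a)$. Filtering by powers of the ideal of $X$, we see that the transition matrix is block triangular, with one block for each $k$. Put $m_k=m-\sum k_ad_a$. The determinant of the $k$-th block has valuation $\phi_{m_k}+h_{m_k}\sum k_a\tau_a$.

By Lemma~\ref{lem:rel}(3), the whole determinant is, up to a unit, that of the change from $x$-monomials to $y$-monomials. By \eqref{eq:det}, its valuation is $\frac mN\dim\K[x]_m\cdot(A(\gamma)+\sum\tau_a)$. In terms of generating functions, these identities read
\[
\sum_m\phi_mz^m=\frac{\prod_a(1-z^{d_a})}{(1-z)^N}\Bigg(\frac{(A(\gamma)+\sum\tau_a)z}{1-z}-\sum_a\frac{\tau_az^{d_a}}{1-z^{d_a}}\Bigg)\,.
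\]
The only pole is at $z=1$. Hence
\[
\lim_{m\to\infty}\frac{(n+1)\phi_m}{mh_m}=A(\gamma)+\sum_a\Big(1-\frac1{d_a}\Big)\tau_a=A(\gamma)+\sum_ae_a\theta_a\,.
\]

For $\lambda>\lambda^*$, $W_m(\lambda)$ is the total weight $W_m^\infty$ of the standard monomials, and $\sigma_m(\lambda)=\phi_m+\lambda W_m^\infty$. The $n+1$ variables with unrestricted exponent have weights $0,1,\dots,1$, so $(n+1)W_m^\infty/(mh_m)\to n$. By \eqref{eq:int},
\[
\sigma_m(\gamma)=\phi_m-\int_0^{\lambda^*}(W_m-W_m^\infty)\,,
\]
and the integrand is non-negative. By Lemma~\ref{lem:gain}, for $0<\lambda<\lambda^*$,
\[
W(\lambda)-n\geq\frac{T(\lambda)}2\Big(1-\frac1{T(\lambda)}\Big)^2\geq\frac{T(\lambda)}{2(D+1)^2}\,.
\]
We conclude by Fatou's lemma.
\end{proof}

\section{Lines of high contact}\label{sec:lines}

In this section, we show that a chart of small defect can be made adapted, with control on the $\tau_a$.

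\subsection{Forms that are small on a cone}

A form that is small on a cone cut out by few forms of lower degree must be nearly singular in small codimension. As in Birch's differencing argument \cite{Bir62}, the point is to discard terms of lower degree. We do this with osculating lines.

\begin{lemma}\label{lem:small}
Let $F$ be a form of degree $k\geq2$ on $\K^N$. Let $g_1,\dots,g_M$ be forms of degrees $<k$, with $2M<N$. Assume that $v(F(\xi))>0$ at every integral common zero $\xi$ of the $g_i$, over every extension of $\K$. Then, over some extension, there are at most $2M(k-1)$ forms such that $\mathrm dF$ is integral at each of their integral common zeros.
\end{lemma}

\begin{proof}
We may assume that $\K$ is complete. The closed Berkovich unit polydisc is compact (\cite{Ber90}), so the hypothesis persists after a small perturbation of the $g_i$. Hence we may assume that they define a reduced cone of codimension $M$. Let $Z$ be one of its components.

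After an $O$-linear change of coordinates, the subspace where the first $N-M$ coordinates vanish misses the reduction of $\PP(Z)$. Extend the Gauss valuation in these coordinates to the algebraic closure $\K'$ of $\K(Z)$. Then the generic point $\xi=(\xi_1,\dots,\xi_N)\in Z(\K')$ is integral, so $F(\xi)$ is integral. By Lemma~\ref{lem:der}, the covector
\[
\ell=\sum_{i\leq N-M}\frac{\partial(F(\xi))}{\partial\xi_i}\,\mathrm d\xi_i
\]
is integral. It agrees with $\mathrm dF(\xi)$ on the tangent space of $Z$. Therefore
\[
\mathrm dF(\xi)-\sum_{i=1}^M\mu_i\,\mathrm dg_i(\xi)=\ell\qquad\text{for some }\mu_i\in\K'\,.
\]

Let $\K_1\subseteq\K'$ be the algebraic closure of $\K(\mu_1,\dots,\mu_M)$. Let $q\geq N-2M$ be the transcendence degree of $\K'/\K_1$. The transcendence degree of a residue extension is at most that of the field extension, and both are additive in towers. They agree for $\K'/\K$, hence also for $\K'/\K_1$. After renumbering, $\xi_1,\dots,\xi_q$ therefore satisfy the hypothesis of Lemma~\ref{lem:der} over $\K_1$. The associated Taylor homomorphism is $\K_1$-linear, and
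\[
\Tay(\xi)=\xi+\big(u,\ \chi_1(u)+\chi_2(u)+\cdots\big)\,,
\]
where $\chi_i$ is a vector of $N-q$ integral forms of degree $i$.

The polynomial map $P=\mathrm dF-\sum\mu_i\,\mathrm dg_i$ is defined over $\K_1$. It has degree at most $k-1$, and its part of degree $k-1$ is $\mathrm dF$. The series $P(\Tay(\xi))=\Tay(\ell)$ is integral. Now let $x=(x',x'')$ be an integral vector with
\[
x''=\chi_1(x')\,,\qquad\chi_2(x')=\dots=\chi_{k-1}(x')=0\,.
\]
These are at most $2M(k-1)$ homogeneous equations. Substituting $u=tx'$ gives $\Tay(\xi)\equiv\xi+tx$ modulo $t^k$. So the coefficient of $t^{k-1}$ in $P(\xi+tx)$ is integral. This coefficient is $\mathrm dF(x)$.
\end{proof}

\subsection{Construction of adapted charts}

Let $\gamma$ be a chart of defect $j$, with $n\geq100jD^6$. Choose the coordinates $x_i$ over $O$ so that
\[
\Lambda=\{x:v(x_i)\geq w_i\text{ for all }i\}\,,\qquad0=w_0\leq w_1\leq\dots\leq w_{N-1}\,.
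\]
The vectors defining $A(\gamma)$ lie in $\Lambda$, so
\begin{equation}\label{eq:A}
A(\gamma)\geq w_1+\dots+w_n\,.
\end{equation}

\begin{lemma}\label{lem:weights}
Let $g=f_b+\sum_{a\neq b}P_af_a$ be a form of degree $d_b$ over $\K$. Let $Z$ be a cone cut out by at most $p\geq0$ forms. Assume that $\mathrm dg(x)$ has valuation $\geq\tau$ on $\Lambda$ for every $x\in Z\cap\Lambda$. Then
\[
\tau\leq e_bw_{k+2c+p}+w_{n+1-k}\qquad(1\leq k\leq n-2c-p)\,.
\]
\end{lemma}

\begin{proof}
There are $c+k-1$ indices $i>n+1-k$. Counting equations, we find $0\neq x\in Z\cap\hat X$ with $x_i=0$ for $i>k+2c+p$, and $\partial g/\partial x_i(x)=0$ for $i>n+1-k$. Scale $x$ so that $v(x)=w_{k+2c+p}$. Then $x\in\Lambda$. By \eqref{eq:smooth}, $v(\partial g/\partial x_i(x))\leq e_bv(x)$ for some $i$, necessarily with $i\leq n+1-k$. By assumption, $v(\partial g/\partial x_i(x))+w_i\geq\tau$.
\end{proof}

We fix the constants
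\[
k_0=32c^2\,,\qquad M=20jD\,,\qquad l=2M(d-1)\,.
\]
Since $c\leq j$ and $2c\leq D$, we have $k_0\leq16jD$ and $k_0+l\leq40jDd$.

\begin{proposition}\label{prop:exist}
After admissible changes preserving the coordinates $x_i$, the chart $\gamma$ is adapted and has the following properties.
\begin{enumerate}
\item The coordinates $x_0,\dots,x_{k_0}$ vanish on $\xi_1,\dots,\xi_c$.
\item For each $a$ and each $\tau<\tau_a$, there is, over some extension, a cone $Z$ cut out by at most $l$ forms such that $\mathrm df_a(x)$ has valuation $\geq\tau$ on $\Lambda$ for all $x\in Z\cap\Lambda$.
\item If $d=2$, then $v(f_b(\xi_a))\geq\tau_b$ for all $a,b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta=\gamma(0)$ and $q=N-1-j$. After renumbering the $u_i$, the vectors $\eta$ and $\partial\gamma/\partial u_i(0)$, $i\leq q$, extend to a basis of $\Lambda$. Divide $\gamma$ by its first component in this basis, which is a unit. Take the next $q$ components as new variables $u_1,\dots,u_q$. Identify $O^q$ with the corresponding direct summand $\Lambda_1\subseteq\Lambda$. Then
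\[
\gamma(\xi,0)=\eta+\xi+\chi(\xi)\,,
\]
where $\chi$ is a vector of $j$ power series on $\Lambda_1$, of order at least two.

We choose $\xi_1,\dots,\xi_c$ inductively, along with decompositions $\Lambda_a=O\xi_a\oplus\Lambda_{a+1}$. At step $a$, let $Z_a$ consist of those $\xi\in\Lambda_a$ such that $x_0(\xi)=\dots=x_{k_0}(\xi)=0$ and
\[
\chi(u_1\xi_1+\dots+u_{a-1}\xi_{a-1}+u_a\xi)
\]
contains no monomial $u^\alpha$ with $|\alpha|_\omega\leq1$ and $0<\alpha_a<d_a$. There are fewer than $D$ such monomials. So $Z_a$ is cut out in $\Lambda$ by at most $(j+c)+(k_0+1)+jD\leq M$ forms of degrees $<d_a$.

Choose $\xi_a\in Z_a$ and $b\geq a$ with $d_b=d_a$ so as to minimize $v(f_b(\xi_a))$, allowing points over all extensions of $\K$. By compactness of the Berkovich polydisc, the minimum $\tau_a$ is attained after extending $\K$. For $\tau<\tau_a$, apply Lemma~\ref{lem:small} to $s^{-\tau}f_b$ in a basis of $\Lambda$. This gives the property in (2) for $f_b$, and Lemma~\ref{lem:weights} then shows that $\tau_a<\infty$. By minimality, $\xi_a$ is primitive in $\Lambda_a$, so it has a complement $\Lambda_{a+1}$.

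Exchange $f_a$ and $f_b$. By minimality again, we can subtract $O$-multiples of $f_a$ from the later equations of the same degree so that they vanish at $\xi_a$. This preserves the vanishing obtained at earlier steps.

Finally, extend $\xi_1,\dots,\xi_c$ to a basis of $\Lambda_1$ and change $u_1,\dots,u_q$ accordingly. The chart is now adapted, and (1) and (2) hold. If $d=2$, then $Z_a\subseteq Z_b$ for $a\geq b$, while $f_b(\xi_a)=0$ for $a<b$. This gives (3).
\end{proof}

\section{Charts of small defect}\label{sec:core}

In this section, we prove the inequality underlying both main theorems.

\begin{theorem}\label{thm:core}
Let $\gamma$ be a chart of defect $j$, with $n\geq100jD^6$ and $A(\gamma)>0$. Then $rS(\gamma)<A(\gamma)$. If $d_1\geq3$, then moreover
\[
(n+1)S(\gamma)\leq\Big(1+\frac en\Big)A(\gamma)\,.
\]
\end{theorem}

We take $\gamma$ as in Proposition~\ref{prop:exist} and write $A=A(\gamma)$. Put
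\[
\theta=\max_a\theta_a\,,\qquad\rho=\theta-\min_a\theta_a+B\,,\qquad C=40jD^3\,.
\]
Proposition~\ref{prop:energy} implies
\begin{equation}\label{eq:main}
(n+1)S(\gamma)\leq A+e\theta-\frac\rho{2(D+1)^2}\,.
\end{equation}
We shall bound $n\theta$ by approximately $A+C\rho$. It is essential that the error does not grow with $n$.

We use the following fact twice. On a projective subvariety $Y$ of dimension $\geq k$ in a projective space,
\begin{equation}\label{eq:rank}
\text{any $c+k-1$ columns of }(\partial f_a/\partial x_i)\text{ have rank }<c\text{ at some point.}
\end{equation}
Indeed, these columns are $c+k-1$ sections of the ample tautological line bundle on $\PP_Y(\bigoplus\mathcal O(e_a))$, which has dimension $\geq c+k-1$. So they have a common zero.

\subsection{The case $d\geq3$}

The next lemma treats all the equations at once.

\begin{lemma}\label{lem:joint}
Let $\mu=\min\{\theta,w_{k_0+1}\}$. If $1\leq k\leq k_0$ and $w_k\leq\mu$, then
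\[
w_{n+1-k}\geq\mu+e_1(\mu-w_k)-dB\,.
\]
\end{lemma}

\begin{proof}
Put $F_a=s^{-\lambda^*}G_a$ and $\xi_a^*=s^{\lambda^*/d_a}\xi_a\in\Lambda^*$. By Proposition~\ref{prop:exist}(1), $v(\xi_a^*)\geq\mu$. For $z\in\Lambda^*$, the polynomials
\[
P_a^z(t)=F_a\Big(z+\sum_bt_b\xi_b^*\Big)
\]
lie in $O[t_1,\dots,t_c]$. By Lemma~\ref{lem:rel}(1), the top-degree part of $P_a^z$ is a unit times $t_a^{d_a}$, modulo the $t_b$ with $d_b<d_a$. So these top-degree parts have no non-trivial common zero, even modulo $\m$. Hence the $P_a^z$ form a regular sequence, and $O[t]/(P_1^z,\dots,P_c^z)$ is finite and free over $O$.

Consider the span of the first $k+1$ coordinate vectors and the $\xi_a$. It has dimension $k+1+c$. By \eqref{eq:rank}, it contains a non-zero point $x=x'+\sum t_a\xi_a^*$ of $\hat X$ at which the columns $i>n+1-k$ of the Jacobian matrix have rank $<c$. Here $x'$ is supported on the indices $\leq k$, and $x'\neq0$ by the previous paragraph.

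Scale $x$ so that $v(x')=\mu+B$. By \eqref{eq:incl}, $z=s^{w_k-\mu}x'$ lies in $\Lambda^*$. The common zeros of the $P_a^z$ are integral, so $v(t_a)\geq\mu-w_k\geq0$. Also, $x$ and $x'$ have the same first $k+1$ coordinates. Thus
\[
x\in s^{\mu-w_k}\Lambda^*\,,\qquad\mu\leq v(x)\leq\mu+B\,.
\]

Write $f_b=\sum_ag'_{ba}F_a$. The polynomial $f_b(x+\sum t_a\xi_a^*)$ in the variables $t$ has valuation $\geq d_b\mu$. Since $O[t]/(P^x)$ is torsion-free, it is a combination of the $P_a^x$ with cofactors of valuation $\geq d_b\mu$. Two systems of cofactors differ by Koszul relations, which vanish at $t=0$. Hence $v(g'_{ba}(x))\geq d_b\mu$.

Now $\mathrm df_b(x)=\sum_a g'_{ba}(x)\,\mathrm dF_a(x)$, and $\mathrm dF_a(x)$ has valuation $\geq e_1(\mu-w_k)$ on $\Lambda^*$. By \eqref{eq:incl},
\[
v\Big(\frac{\partial f_b}{\partial x_i}(x)\Big)+w_i+B\geq d_b\mu+e_1(\mu-w_k)\qquad\text{for all }b,i\,.
\]
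By \eqref{eq:smooth} and the choice of $x$, there are $b$ and $i\leq n+1-k$ for which the first term equals $e_bv(x)\leq e_b(\mu+B)$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:cubic}
If $d\geq3$, then $A\geq(n-1)\theta-C\rho$. If $d_1\geq3$, then $A\geq n\theta-C\rho$.
\end{proposition}

\begin{proof}
For $1\leq k\leq n$, let $p_k=\max\{w_{n+1-k}-\theta,0\}$ and $q_k=\max\{\theta-w_k,0\}$. Put $q_k=0$ for $k>n$. Then $\theta\geq q_1\geq q_2\geq\cdots$, and by \eqref{eq:A},
\[
A-n\theta\geq\sum_kp_k-\sum_kq_k\,.
\]
Let $\kappa=\min\{e_1,2\}$. We have three lower bounds for $p_k$:
\begin{align}
p_k&\geq\kappa q_k-3q_{k_0+1}-d\rho\qquad(k\leq k_0)\,,\label{eq:p1}\\
p_k&\geq2q_{k+2c}-d\rho\,,\label{eq:p2}\\
p_k&\geq q_{k+2c+l}\,.\label{eq:p3}
\end{align}
Each is trivial when the first $q$ on its right-hand side is zero. Otherwise, \eqref{eq:p1} is Lemma~\ref{lem:joint}, since $\theta-\mu=q_{k_0+1}$. For \eqref{eq:p2}, apply Lemma~\ref{lem:weights} with $p=0$ to $g=f_c(\xi_c)G_c$. By Lemma~\ref{lem:rel}, this form equals $f_c$ modulo equations of lower degree, and has valuation $\geq d(\theta-\rho)$ on $\Lambda$. For \eqref{eq:p3}, apply Lemma~\ref{lem:weights} and Proposition~\ref{prop:exist}(2) to an equation $f_b$ with $\theta_b=\theta$.

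Let $0\leq k_1\leq8c^2-4c$ and $k_2=k_0+l$, so that $dk_2\leq C$. Use \eqref{eq:p1} for $k\leq k_1$, \eqref{eq:p2} for $k_1<k\leq k_2$, and \eqref{eq:p3} for $k>k_2$. Writing $Q(x,y)=\sum_{x<k\leq y}q_k$, we get
\[
\begin{split}
A-n\theta+C\rho\geq{}&(\kappa-1)Q(0,k_1)-Q(k_1,k_1+2c)+Q(k_1+2c,k_2+2c)\\
&-3k_1q_{k_0+1}-Q(k_2+2c,k_2+2c+l)\,.
\end{split}
\]
Since $k_0\geq4k_1+4c$ and $(q_k)$ is non-increasing,
\[
Q(k_1+4c,k_0)\geq3k_1q_{k_0+1}\,,\qquad Q(k_0,k_2+2c)\geq Q(k_2+2c,k_2+2c+l)\,.
\]
Therefore
\[
A-n\theta+C\rho\geq(\kappa-1)Q(0,k_1)-2c\,(q_{k_1+1}-q_{k_1+4c+1})\,.
\]
If $d_1\geq3$, then $\kappa=2$, and the right-hand side is non-negative for $k_1=2c$. In general, let $k_1$ run over $0,4c,\dots,4c(2c-1)$. The $2c$ differences $q_{k_1+1}-q_{k_1+4c+1}$ have sum at most $\theta$. So for one choice of $k_1$, the right-hand side is at least $-\theta$.
\end{proof}

\subsection{Intersections of quadrics}

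When $d=2$, the factor $2$ in \eqref{eq:p2} is lost. We use a determinant instead.

\begin{proposition}\label{prop:quad}
If $d=2$, then $A\geq r\theta-C\rho$. If moreover $\rho=0$, then $A\geq n\theta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rel} and Proposition~\ref{prop:exist}(3), each $f_a$ has valuation $\geq2(\theta-\rho)$ on $\Lambda$. Choose $b$ with $\theta_b=\theta$.

By smoothness, the reductions of the other equations have no common zero on the projectivized kernel of the reduction of $f_b$. So this kernel has dimension $p<c$. By Bertini's theorem, some $O$-linear combination $f$ of the equations reduces to a non-degenerate form on it. Then the coefficient of $t^p$ in $\det(f_b+tf)$ is a unit. Hence there is $t$ with $v(t)=2\rho$ such that $F=f_b+tf$ satisfies $v(\det F)\leq2c\rho$.

Consider the elementary divisors of $F$ as a bilinear form on $\Lambda$. All have valuation $\geq2(\theta-\rho)$. For $\tau<2\theta$, at most $l$ of them have valuation $<\tau$, because every subspace of dimension $l+1$ meets the cone of Proposition~\ref{prop:exist}(2) non-trivially. Therefore
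\[
2\sum_{i=0}^{N-1}w_i+v(\det F)\geq2N\theta-2l\rho\,.
\]
The vectors in \eqref{eq:det} lie in $\Lambda$, so $A+2c\theta\geq\sum_{i=0}^{N-1}w_i$. Since $r=N-2c$ and $c+l\leq C$, the first assertion follows.

Let $\rho=0$. Then $x_ix_{i'}$ occurs in the reduction of an equation only if $w_i+w_{i'}\geq2\theta$. Suppose that $w_k+w_{n+1-k}<2\theta$ for some $1\leq k\leq(n+1)/2$. Then the reduction of $X$ contains the $k$-plane $\{x_i=0:i>k\}$. Along this plane, only the $c+k-1$ columns $i>n+1-k$ of the Jacobian matrix can be non-zero. By \eqref{eq:rank}, this contradicts smoothness. So $w_k+w_{n+1-k}\geq2\theta$ for all $k$, and \eqref{eq:A} gives $A\geq n\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Since $D\geq3$, we have $(D-1)(D+1)^2\leq\frac{32}{27}D^3$. Hence
\[
2(D+1)^2eC\leq95jD^6<r\,.
\]
If $A\geq p\theta-C\rho$ with $p\geq r$, then \eqref{eq:main} gives $(n+1)S(\gamma)\leq(1+e/p)A$, with strict inequality if $\rho>0$. Note that $1+e/r=(n+1)/r$.

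If $d_1\geq3$, take $p=n>r$. If $d_1=2<d$, then $e\geq3$ and we take $p=n-1>r$. If $d=2$, take $p=r$ when $\rho>0$ and $p=n$ when $\rho=0$. In each case, $rS(\gamma)<A$.
\end{proof}

\section{Stability thresholds}\label{sec:thr}

In this section, $X$ is a smooth complete intersection over $\C$.

\subsection{K-stability}

We use the following results.
\begin{enumerate}
\item[(a)] A general Fano complete intersection with $D\geq3$ is K-stable (\cite{CDG26}).
\item[(b)] After a finite base change, a family of K-stable Fano manifolds over a punctured curve extends to a $\mathbb Q$-Gorenstein family whose central fibre is a K-polystable klt Fano variety. Such a variety admits a K\"ahler--Einstein metric (\cite{LXZ22}).
\item[(c)] The tangent sheaf of a K\"ahler--Einstein klt Fano variety is slope semistable for the anticanonical polarization (\cite[Theorem~A]{DGP24}).
\item[(d)] Let $X'$ be a K-semistable Fano variety and $0<\epsilon<1$. Then $(X',(1-\epsilon)\Delta)$ is klt for every anticanonical basis type divisor $\Delta$ of sufficiently divisible level (\cite{BJ20}).
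\item[(e)] If $n\geq3$ and $D\geq3$, then $\operatorname{Aut}(X)$ is finite (\cite{Ben13}). So $X$ is K-stable as soon as it is K-polystable.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (a), $X$ is the central fibre of a family $\cX$ of smooth complete intersections over the germ of a curve, whose other fibres are K-stable. By (b), after a base change there is a family $\cX'$ that agrees with $\cX$ away from the central fibre and has K-polystable central fibre $X'$. Let $t$ be a parameter on the base and let $v=\ord_{X'}$, so that $v(t)=1$.

Relative \'etale coordinates at the generic point of $X'$ give $n$ commuting bounded derivations of $\C(\cX)$, vanishing on functions from the base. Normalize the homogeneous coordinates so that $v(x)=0$ and, say, $x_0=1$. As in Example~\ref{ex:div}, $\gamma=\Tay(x)$ is a chart. The number $A=A(\gamma)$ is the discrepancy of $X'$ over $\cX$, which is also its log discrepancy for $(\cX,X)$.

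Extend $\mathcal O(1)$ to a reflexive sheaf $\mathcal H$ on $\cX'$, generated by $x_0$ at the generic point of $X'$. Since $X'$ is irreducible and principal, $\mathcal H^{[r]}\cong\mathcal O(-K_{\cX'})$.

\emph{Step 1: $A\leq rS(\gamma)$.} We compare the two families as in \cite{BX19}. Let $m$ be sufficiently divisible. Choose a basis $(g_i)$ of $H^0(\cX,\mathcal O(m))$ such that $(t^{-t_i}g_i)$ is a basis of $H^0(\cX',\mathcal H^{[m]})$. Put $\Delta=\frac r{mh_m}\sum\operatorname{div}(g_i)$. Its strict transform $\Delta'$ on $\cX'$ restricts to an anticanonical basis type divisor on $X'$. By \eqref{eq:basis},
\[
v(\Delta)=\frac r{mh_m}\sum_it_i\leq\frac{r\sigma_m(\gamma)}{mh_m}\,.
\]
On a common resolution, the pull-backs of $K_{\cX}+X+\Delta$ and $K_{\cX'}+X'+\Delta'$ differ by a numerically trivial vertical divisor, hence by a multiple of the central fibre. Let $A'$ be the log discrepancy of $X$ for $(\cX',X')$. Comparing coefficients along $X$ and $X'$ gives
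\[
A-v(\Delta)=\ord_X(\Delta')-A'\,.
\]
By (d) and inversion of adjunction, $(1-\epsilon)\ord_X(\Delta')\leq A'$. Let $m\to\infty$ and then $\epsilon\to0$.

\emph{Step 2: the defect satisfies $j\leq e$.} A basis of $H^0(\cX',\mathcal H)$ restricts to $N$ linearly independent sections on the smooth locus of $X'$. Their Taylor coefficients at the generic point have rank $N$. So in the coordinates given by this basis, $\Lambda=O^N$, and the $1$-jets of these sections have generic rank $N-j$.

On the smooth locus, filter $\mathcal O^N$ by the kernels of the maps to the jet bundles of $\mathcal H$. The $k$-th graded piece, of rank $\rho_k$ say, embeds in $\operatorname{Sym}^k\Omega_{X'}\otimes\mathcal H$. We have $\rho_0=1$, $\rho_1=N-1-j$ and $\sum_{k\geq2}\rho_k=j$.

Restrict to a general complete intersection curve of large degree, which lies in the smooth locus. Normalize degrees so that $\deg\mathcal H=1$. By (c) and the Mehta--Ramanathan theorem, $\operatorname{Sym}^k\Omega_{X'}\otimes\mathcal H$ is semistable on this curve, of slope $1-kr/n$. Summing degrees gives $0\leq\sum_k\rho_k(1-kr/n)$. Hence
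\[
N-1+j\leq\sum_kk\rho_k\leq\frac{Nn}r\,.
\]
As $N=r+e+c$, this says $j\leq e+(e-1)(e+c)/r<e+1$.

\emph{Step 3.} By Step~2, $n\geq100jD^6$. By Step~1 and Theorem~\ref{thm:core}, $A=0$. Since $\cX$ is smooth, $X'$ is not exceptional over $\cX$, so it is the strict transform of $X$. The two families are then isomorphic in codimension one. Their anticanonical divisors are relatively ample, so they are isomorphic. Thus $X$ is K-polystable, and we conclude by (e).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KE}]
If $D\leq2$, the manifold is a projective space or a quadric. Otherwise, replace the ambient space by the linear span, so that the codimension satisfies $c\leq D-1$. By \cite{BEL91}, which sharpens a theorem of Barth--Van de Ven, a smooth subvariety of $\PP^{n+c}$ of codimension $c$ and degree at most $(n+c)/(2c)$ is a complete intersection. Apply Theorem~\ref{thm:main} and \cite{CDS15}, \cite{Tia15}.
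\end{proof}

\subsection{The sharp bound}

Let $\gamma$ be the chart of a divisor $E$, as in Example~\ref{ex:div}. We now take $\omega=(1,\dots,1)$ and write $|\alpha|=|\alpha|_\omega$. For $\lambda>0$, put $\gamma^\lambda(u)=\gamma(s^\lambda u)$. Then
\[
A(\gamma^\lambda)=A_X(E)+n\lambda\,,\qquad\sigma_m(\gamma^\lambda)=\sigma_m(\lambda)\,.
\]
Take as coordinates a basis of $R_1$ with distinct leading exponents, scaled to have $v_\lambda=0$. In these coordinates, the coefficients of $\gamma^\lambda$ generate $O^N$. So $\gamma^\lambda$ is a chart, and its defect $j(\lambda)$ is the number of $\alpha\in I_1(\lambda)$ with $|\alpha|\geq2$. For large $\lambda$, the set $I_1(\lambda)$ contains all $\alpha$ with $|\alpha|\leq1$, so $j(\lambda)=c$.

\begin{lemma}\label{lem:defect}
Let $\epsilon=1/(4e+4)$ and $J(e)=(1+2e\epsilon^{-4})^{1/\epsilon}$. If $W(\lambda)\leq n+e$, then $j(\lambda)\leq J(e)$.
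\end{lemma}

\begin{proof}
We first show that $\Delta=\Delta(\lambda)$ is stable under decreasing a coordinate. By the proof of Lemma~\ref{lem:lead}, each $\alpha\in I_m(\lambda)$ is the leading exponent of a form $g$ with coefficients in $\C(X)$. Let $\partial_ig$ be obtained by differentiating these coefficients. Writing $g(\gamma)=\sum g_\beta u^\beta$, we have
\[
(\partial_ig)(\gamma)=\sum_\beta(\partial_ig_\beta)u^\beta-\frac{\partial}{\partial u_i}\,g(\gamma)\,.
\]
The first series has $v_\lambda\geq v_\lambda(g)$. If $\alpha_i>0$, the second has $v_\lambda=v_\lambda(g)-\lambda$, and its leading exponent is $\alpha$ with $\alpha_i$ lowered by one. So this exponent lies in $I_m(\lambda)$, and the claim follows.

Let $\|\cdot\|$ be the gauge function of $\Delta$ on $\R_{\geq0}^n$, and let $Z=n!\vol\Delta\geq1$. For the probability density $Z^{-1}\exp(-\|x\|)$, the mean of $\|x\|$ is $n$ and the mean of $|x|$ is $W(\lambda)$. Its entropy relative to the product density $\exp(-|x|)$ is therefore $W(\lambda)-n-\log Z\leq e$. By superadditivity, the entropies $H_i$ of its marginals relative to $\exp(-t)$ satisfy $\sum H_i\leq e$.

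By the first paragraph, the $i$-th marginal density is bounded by its value at zero, which is
\[
b_i=Z^{-1}(n-1)!\vol_{n-1}(\Delta\cap\{x_i=0\})\,.
\]
So the mean of $x_i$ is at least $1/(2b_i)$. The variational formula for entropy, tested on $t/2$, gives $H_i\geq1/(4b_i)-\log2$. Hence $b_i\geq\epsilon$ for all $i$.

If $b_i\leq1-\epsilon$, the marginal and the exponential law give masses to $[0,\epsilon]$ that differ by at least $\epsilon^2/2$. Pinsker's inequality then gives $H_i\geq\epsilon^4/2$. So at most $2e\epsilon^{-4}$ indices have $b_i\leq1-\epsilon$.

For $\alpha\in\Delta$, the pyramids with apex $\alpha$ over the coordinate facets have disjoint interiors, so $\sum b_i\alpha_i\leq1$. If $\alpha$ is integral and $|\alpha|\geq2$, it follows that $|\alpha|\leq1/\epsilon$, and that $b_i\leq1-\epsilon$ whenever $\alpha_i>0$. There are at most $J(e)$ such $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
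Let $\lambda_0<\infty$ be the infimum of the $\lambda>0$ with $j(\lambda)\leq J(e)$. By Lemma~\ref{lem:defect}, $W>n+e$ on $(0,\lambda_0)$. Take $\lambda$ with $j(\lambda)\leq J(e)$. By \eqref{eq:int}, Fatou's lemma and Theorem~\ref{thm:core},
\[
(n+1)S(\gamma)+(n+e)\lambda_0\leq(n+1)S(\gamma^\lambda)\leq\Big(1+\frac en\Big)\big(A_X(E)+n\lambda\big)\,.
\]
Letting $\lambda\to\lambda_0$ gives $(n+1)S_H(E)\leq(1+e/n)A_X(E)$. Therefore
\begin{equation}\label{eq:delta}
\delta(-K_X)=\frac{\delta(H)}r\geq\frac{n(n+1)}{r(n+e)}=\frac{n(n+1)}{n(n+1)-e(e-1)}\,.
\end{equation}

For the equality case, take
\[
f_a=x_0^{e_a}x_{n+a}+g_a(x_1,\dots,x_{n+c})
\]
with general forms $g_a$ of degrees $d_a$. Then $X$ is smooth at $p=[1:0:\dots:0]$, and elsewhere by Bertini's theorem. We have $\ord_p(x_{n+a})\geq d_a$. The coordinate ring is finite and free over $\C[x_0,x_{c+1},\dots,x_{n+c}]$. The orders of these $n+1$ variables add up to at least $n-c+\sum d_a=n+e$. So the exceptional divisor $E$ of the blow-up of $p$ has $A_X(E)=n$ and $(n+1)S_H(E)\geq n+e$. Hence equality holds in \eqref{eq:delta}.

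Since $n>e(e-1)$, this value is less than $\frac{n+1}n$. The assertions about $\delta_{\mathrm{pp}}$ now follow from \cite[Theorem~1.1]{Xia23}.
\end{proof}

\section{Further problems}\label{sec:further}

\subsection{The remaining dimensions}

We have not optimized the bound $100D^7$. However, Proposition~\ref{prop:exist} needs many more variables than contact conditions. So this method alone will not prove Conjecture~\ref{conj} when $e$ is comparable with $n$.

\subsection{Thresholds in the presence of quadrics}

What is the least value of $\delta$ when $d_1=2$? The answer differs from that of Theorem~\ref{thm:sharp}, even in large dimension.

\begin{example}\label{ex:quadrics}
Let $P$ be a monic polynomial of degree $n+3$ with simple roots. On $\C[z]/(P)$, the sums of the residues of $x(z)^2/P$ and of $zx(z)^2/P$ define a smooth intersection of two quadrics. Write $x(z)=\sum x_iz^i$ and give $x_i$ the weight $i$. The initial forms of the two quadrics form a regular sequence, with weights $n+2$ and $n+1$.

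Let $E$ be given by the weighted blow-up of $[1:0:\dots:0]$, with weights $1,\dots,n$ on the local coordinates $x_1,\dots,x_n$. Then $\ord_E(x_i)\geq i$ for all $i$, and $A_X(E)=n(n+1)/2$. Hence
\[
(n+1)S_H(E)\geq\sum_{i=0}^{n+2}i-\frac{2n+3}2=A_X(E)+n+\frac32>\Big(1+\frac2n\Big)A_X(E)\,.
\]
So \eqref{eq:delta} fails.
\end{example}

\subsection{Singular limits}

Step~2 in the proof of Theorem~\ref{thm:main} applies to every K-polystable limit of complete intersections. It would be interesting to use it to describe the whole K-moduli space when the degree is fixed and the dimension is large.

\end{document}
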